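\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\func}[1]{\textnormal{\scshape #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\old}{\operatorname{old}}
\newcommand{\tp}{\operatorname{top}}

\title{Decremental Connectivity in $\mathrm{poly}(\lg\lg n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show how to maintain connectivity in an arbitrary undirected graph under edge deletions in $(\lg\lg n)^{O(1)}$ amortized expected time per edge. Queries take $O(\lg\lg n/\lg\lg\lg n)$ worst-case time and are correct with high probability. For general sparse graphs, every previous bound was at least logarithmic, so the improvement is exponential. The result shows that the $\Omega(\lg n)$ lower bound of P\v{a}tra\c{s}cu and Demaine for fully dynamic connectivity has no counterpart for deletions alone, on any family of graphs. It answers their question about the complexity of decremental connectivity up to a factor polynomial in $\lg\lg n$. We also obtain a trade-off, one end of which is constant query time with $O(\lg^\eps n)$ amortized time per edge.
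\end{abstract}

\section{Introduction}

Connectivity is the standard benchmark for data structures on changing graphs. If edges are only inserted, the problem is union-find, whose amortized cost is the inverse Ackermann function \cite{Tar75,FS89}. If edges are both inserted and deleted, P\v{a}tra\c{s}cu and Demaine \cite{PD06} proved that some operation must cost $\Omega(\lg n)$. In the remaining, \emph{decremental}, version, we are given a graph and its edges are deleted one at a time. Their paper ends by asking for the complexity of this version. For sparse graphs, it has not been known which of the other two versions it resembles.

Two methods have produced sublogarithmic decremental bounds. The first cuts the graph into tiny pieces with small boundaries. It gives linear total time for forests, planar graphs and minor-free graphs \cite{ASS97,LS17,HR21}, but it needs separators. The second replaces the graph by a sparse random certificate \cite{Tho99,AKL23}. It costs constant time per edge but polylogarithmic time per vertex, so it needs a high average degree. A bounded-degree expander defeats both methods. The underlying obstacle is that components can split in a balanced way through $\lg n$ generations. An algorithm that merely looks at the smaller side of each split has already spent $\Omega(n\lg n)$ time.

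This paper removes the obstacle for all graphs. We process any sequence of deletions in $(m+n)(\lg\lg n)^{O(1)}$ expected total time, while answering each query in $o(\lg\lg n)$ time.

The main idea is to make the graph dense, by contracting it onto $n/\lg^{O(1)}n$ random centers. The contraction cannot stay fixed, because in an expander a constant fraction of the deletions can force some vertex to change its center. The contracted graph is therefore fully dynamic, and it undergoes at least as many updates as the original. We show that its edges can be arranged in a few \emph{layers}, so that each edge appears and moves only inside components of the layers below it. Each layer then looks decremental once the lower layers are contracted, and almost none of its updates has to reach a data structure with logarithmic costs.

Section \ref{sec:frame} describes this framework and solves the problem posed by one layer. Section \ref{sec:sparse} constructs the layers for an arbitrary graph. In this construction, an average edge may move between centers about $\sqrt{\lg n}$ times, which is more than we can afford. However, edges move in groups, and Section \ref{sec:store} shows how to move $\sqrt{\lg n}$ of them for roughly the price of one. Section \ref{sec:open} lists some open problems.

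\section{Results}

The decremental connectivity problem starts from a simple undirected graph $G$ with $n$ vertices and $m$ edges, and has two operations:
\begin{description}
\item[\quad $\func{delete}(e)$:] remove the edge $e$ from $G$.
\item[\quad $\func{connected}(u,v)$:] report whether $G$ currently has a path from $u$ to $v$.
\end{description}
We say that a data structure has amortized update time $t_u$ if preprocessing and all deletions together take $O((m+n)t_u)$ expected time. We let $t_q$ be the worst-case time of a query.

\begin{theorem}\label{thm:main}
There is a randomized data structure for decremental connectivity in general graphs with
\[ t_u=(\lg\lg n)^{O(1)} \qquad\text{and}\qquad t_q=O\!\left(\frac{\lg\lg n}{\lg\lg\lg n}\right). \]
It runs on a word RAM. For any desired constant $\gamma$, all of its answers are correct with probability $1-O(n^{-\gamma})$.
\end{theorem}

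This is one end of a trade-off.

\begin{theorem}\label{thm:trade}
There is a constant $C$ such that, for every $t_u\ge(\lg\lg n)^C$, the guarantees of Theorem \ref{thm:main} hold with amortized update time $t_u$ and $t_q=O(1+\lg\lg n/\lg t_u)$. In particular, $t_u=\lg^\eps n$ and $t_q=O(1)$ are achievable for every constant $\eps>0$.
\end{theorem}

By comparison, the fully dynamic problem requires $\max\{t_u,t_q\}=\Omega(\lg n)$, and constant query time forces $t_u=n^{\Omega(1)}$ \cite{PD06}. These lower bounds allow amortization and polynomially small error, as our theorems do. The separation between the two problems is therefore unconditional.

We do not reach constant amortized time, so the exact complexity remains open. The exponent of $\lg\lg n$ in our bound is large, and we have not tried to reduce it.

\section{Previous Work}

\subsection{Upper Bounds}

Even and Shiloach \cite{ES81} gave a decremental structure with total time $O(mn)$. Polylogarithmic bounds came from fully dynamic structures, starting with Henzinger and King \cite{HK99} and Holm, de~Lichtenberg and Thorup \cite{HLT01}. The best published update time of this kind is $O(\lg n(\lg\lg n)^2)$, by Huang, Huang, Kopelowitz, Pettie and Thorup \cite{HHKPT23}. To our knowledge, it is also the best published decremental bound for general graphs with $m=O(n)$.

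For denser graphs, Thorup \cite{Tho99} obtained total time $O(m\lg(n^2/m))+n\lg^{O(1)}n$. Aamand, Karczmarz, {\L}\k{a}cki, Parotsidis, Rasmussen and Thorup \cite{AKL23} improved this to $O(m+n\lg^7n)$, with the same Monte Carlo guarantee as ours. Their bound is optimal for $m\ge n\lg^7n$, and it is the work closest to this paper. For sparse graphs, linear total time is known on forests \cite{ASS97}, planar graphs \cite{LS17} and minor-free graphs \cite{HR21}.

\subsection{Lower Bounds}

No improvement to fully dynamic structures could give Theorem \ref{thm:main}. Besides the bound of \cite{PD06}, P\v{a}tra\c{s}cu and Thorup \cite{PT11} show that a zero-error fully dynamic structure with $t_u=o(\lg n)$ has $t_q\ge n^{1-o(1)}$. Amortization is also essential. By the marked-ancestor bound of Alstrup, Husfeldt and Rauhe \cite{AHR98}, polylogarithmic worst-case deletions force $t_q=\Omega(\lg n/\lg\lg n)$, even on trees.

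\subsection{Techniques We Build On}

The rounds of Section \ref{sec:rounds}, which alternate sampling with the removal of small cuts, adapt the certificate of \cite{AKL23}. Recovering cut edges by cancellation modulo 2 goes back to \cite{AGM12,KKM13}.

Our hierarchy uses ball growing and contraction in the manner of Alon, Karp, Peleg and West \cite{AKPW95}. Dynamic hierarchies of this type, based on Even--Shiloach trees, appear in \cite{FG19,CZ20}. Random centers \cite{RZ12} and random tie-breaking between centers \cite{BKS12,FG19} are standard. Ordering the edges between Voronoi cells by distance is reminiscent of Mehlhorn's Steiner tree algorithm \cite{Meh88}.

Section \ref{sec:store} uses Euler tour trees \cite{HK99}, path copying \cite{ST86} and packed sorting \cite{AH97}, with batching in the spirit of Chan and P\v{a}tra\c{s}cu \cite{CP10}. The new ingredients are the layering that makes a changing contraction behave decrementally, and a cut-recovery structure that supports moving edges in bulk.

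\section{Models}\label{sec:model}

We use a word RAM with $\Theta(\lg n)$-bit words and access to random words. Logarithms are in base 2. The deletion sequence is fixed in advance. This also covers an adversary who sees the answers to queries, because until the first error those answers reveal nothing about our random choices.

We replace each vertex of degree $d>3$ by a path of $d$ vertices, whose edges are never deleted, and give each path vertex one of the original edges. The new graph has between $n$ and $n+2m\le n^2$ vertices. Thus, \emph{from now on $G$ has maximum degree 3}, and $n$ is its number of vertices. We assume that $n$ exceeds a suitable constant.

Let $\nu$ be the power of four with $\lg n\le\nu<4\lg n$. The data structure has an integer parameter $t$ with
\[ (\lg\nu)^{180}\le t\le\nu^{\eps_0}. \]
The notation $\Ot(\cdot)$ hides a factor $t^{O(1)}$ with an absolute exponent. In particular, it hides polynomials in $\lg\lg n$. We choose the constant $\eps_0>0$ so that every hidden factor is $O(\nu^{1/4})$. We will achieve expected total time $\Ot(n)$ and query time $O(L)$, where
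\[ L=1+\lceil 30\log_t\nu\rceil . \]
Both theorems follow by taking $t$ to be a small power of $t_u$, capped at $\nu^{\eps_0}$.

In three places we declare an unlikely event to be a \emph{failure}. These events have total probability $O(n^{-\gamma-2})$. All claims and all expectations refer to the execution before the first failure. To account for the rest, we abandon the execution after time $n^{\gamma+2}$ and answer arbitrarily from then on. This adds $O(1)$ to the expected time and, by Markov's inequality, $O(n^{-\gamma})$ to the error probability.

We use one dynamic graph result as a black box. The deterministic structure of Holm, de~Lichtenberg and Thorup \cite{HLT01}, which we call an \emph{HDT structure}, maintains a spanning forest of an initially edgeless graph on at most $r$ vertices. It supports insertions, deletions and connectivity queries in $O(\lg^2r)$ amortized time. Parallel edges are handled by keeping multiplicities.

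\section{Connectivity Among Few Centers}\label{sec:frame}

\subsection{General Framework}

We represent $G$ by a rooted forest together with a set of links. The nodes of the forest are called \emph{elements}. Some elements are \emph{centers}, and these are always roots. If the root above an element $q$ is a center, we call it the \emph{location} of $q$, written $\loc(q)$. A \emph{link} has two \emph{ends}. Each end is attached to an element that has a location, and shares that location. Thus the links form a multigraph on the centers.

Every link belongs, for its whole life, to one of the \emph{layers} $1,\dots,\Lambda$. Let $\Pi_\ell$ be the partition of the centers into the components formed by the links of layers at most $\ell$. In particular, $\Pi_0$ consists of singletons. We refer to the parts of a partition as \emph{classes}.

Each deletion in $G$ causes a \emph{step}, which changes the representation in the following order. It creates elements, and destroys links. It \emph{prunes} some elements from their parents, and then \emph{grafts} some roots onto new parents. Finally, it moves some ends to other elements, and creates links. Ends may lack a location in the middle of a step. The \emph{traffic} of a prune or graft is the number of ends in the subtree that it displaces.

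Each new center comes with an older center, its \emph{twin}. By the \emph{old} $\Pi_\ell$ we mean the partition before the step, with each new center added to the class of its twin. The step is \emph{tame} if the following hold for every $\ell$ and every link of layer $\ell$ that is present after the step:
\begin{description}
\item[(T1)] If the link existed before, then the old and new locations of each of its ends lie in the same class of the old $\Pi_{\ell-1}$.
\item[(T2)] If the link is new, then its two ends are located in the same class of the old $\Pi_{\ell-1}$.
\end{description}

To see why tameness is plausible, suppose that every vertex is close to a center, and assign it to a nearest one. The subgraph of vertices within distance $d$ of the centers only shrinks over time. A vertex at distance $d$ may switch centers often, but all of its nearest centers lie in one component of this subgraph. This suggests ordering the links by distance. Section \ref{sec:sparse} develops the suggestion into the following lemma.

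\begin{lemma}\label{lem:cluster}
In $\Ot(n)$ expected total time, we can maintain a representation with $\Lambda=\Ot(1)$ layers and the following properties.
\begin{enumerate}
\item[(a)] Every step is tame.
\item[(b)] Every vertex $v$ has an element $\tp(v)$ of depth at most $L$. If $\tp(v)$ has no location, then all vertices in the component of $v$ store a name that identifies the component. If $\tp(u)$ and $\tp(v)$ have locations, then $u$ and $v$ are connected exactly when these locations are in the same class of $\Pi_\Lambda$.
\item[(c)] Every tree has $2^{\Ot(1)}$ elements, and every element carries $O(1)$ ends.
\item[(d)] The number $N$ of centers ever created is at most $Ln$, and $E[N]=\Ot(n/\nu^{30})$. The expected total number of changes to the representation is $\Ot(n)$. The expected total traffic is $\Ot(n\sqrt\nu)$.
\end{enumerate}
\end{lemma}

We store a partition as a list of centers for each class, with a pointer from each center to its class. A \emph{split} of a class in two is reported by listing the side with fewer centers.

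\begin{lemma}\label{lem:layer}
Suppose that, in each step, we are given a sequence of splits that turns the old $\Pi_{\ell-1}$ into the new one. Then we can maintain $\Pi_\ell$, and report such a sequence for it, in $\Ot(n)$ expected total time.
\end{lemma}

We first check that these lemmas give our theorems. The new $\Pi_0$ is obtained from the old one by splitting each new center away. We apply Lemma \ref{lem:layer} to $\ell=1,\dots,\Lambda$ in order, with each layer keeping private copies of the forest and of its input partition. Initialization is treated as a step in which every old partition has a single class, so it is trivially tame. The total expected time is $\Ot(n)$. A query follows at most $L$ parent pointers from each of $\tp(u)$ and $\tp(v)$, and compares two classes or two names.

The rest of this section proves Lemma \ref{lem:layer}. We fix $\ell$, and ``link'' means a link of layer $\ell$. A link \emph{leaves} a set of centers if exactly one of its ends is located in the set.

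\subsection{Tracked and Hidden Links}

A few links will be \emph{tracked}, and we may spend polylogarithmic time on each of them. The others are \emph{hidden}. A hidden link can become tracked, but not the reverse. Let $T$ be the number of links that are ever tracked. The forest and the links are kept in the following \emph{store}, which we construct in Section \ref{sec:store}.

\begin{lemma}\label{lem:store}
There is a data structure that supports all changes to the representation, as well as making a hidden link tracked, in total time $\Ot(U)$. Here $U$ is $n$, plus the number of these updates, plus the total traffic divided by $\sqrt\nu$. It finds the location of an end, or the number of tracked ends located at a center, in $\Ot(1)$ time. It lists those tracked ends in $\Ot(1)$ time each.

It also maintains a nondecreasing \emph{price} $w(c)\ge\nu$ for every center, with
\[ \sum_c w(c)\le N\nu^{25}+\Ot(U/\nu^{5/2}). \]
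Given a set $S$ of centers that is left by at most $\nu^8$ hidden links, it lists these links in expected time $O(\sum_{c\in S}w(c))$, barring failure. This holds for any sequence of operations that is independent of the store's own random choices.
\end{lemma}

We amortize with the following form of the smaller-half argument.

\begin{lemma}\label{lem:half}
Consider disjoint sets of items with weights at least 1. Items may be inserted and removed, and a set may be split in two. If $W$ is the total weight ever inserted, then the lighter sides of all splits have total weight at most $W\lg W$.
\end{lemma}

\begin{proof}
The splits form a binary forest whose nodes are the sets. Assign each item to some leaf below the last set that contains it. At any time, the weight of a set is at most the weight assigned below it. Charge each split to the items assigned below the child with less assigned weight. Each time an item is charged, the assigned weight of its subtree at least halves, so it is charged at most $\lg W$ times.
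\end{proof}

In our applications $\lg W=O(\nu)$. We find the lighter side by walking through the centers of both sides, always advancing on the side whose weight so far is smaller.

We will repeatedly need a subroutine that we call a \emph{contraction}. Its input is a partition $P$, subject to splits, and a set $D$ of tracked links, subject to deletions. Ends must stay in their classes of $P$, except as dictated by splits, and a new link must have both ends in one class. The contraction maintains the partition $P+D$, obtained by merging classes along the links of $D$, and reports its splits.

The contraction keeps an HDT structure whose vertices are the classes of $P$ and whose edges are the links of $D$ that join different classes. When a class splits, we find its lighter side, giving weight 1 to each center and each tracked end. We create a vertex for this side and join it to the old vertex by a temporary edge. We then go through the tracked ends on this side, and insert or reroute the corresponding edges of $D$, always inserting before deleting. So far, the components have not changed. Finally, we delete the temporary edge.

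Whenever deleting a temporary edge or a link of $D$ disconnects the graph, we search the two spanning trees in lockstep, and report the side with fewer centers. By Lemma \ref{lem:half}, a contraction takes total time $O((N+T)\nu^3)$.

\subsection{Proof of Lemma \ref{lem:layer}}\label{sec:rounds}

We handle a step in four stages.
\begin{enumerate}
\item Add each new center to the class of its twin, in every partition that the layer keeps.
\item Delete the destroyed links, one at a time.
\item Apply the prunes, grafts, moves and link creations to the store.
\item Apply the splits of $\Pi_{\ell-1}$, one at a time.
\end{enumerate}
Every partition that we keep is a coarsening of our copy of $\Pi_{\ell-1}$, which is still the old one during stage 3. By tameness, that stage leaves every end in its class, and creates links only inside classes. It disturbs none of the invariants below, and needs no work beyond updating the store and initializing the new links. We call each deletion in stage 2, and each split in stage 4, an \emph{event}.

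\paragraph{Rounds.}
Let $J=\lceil\lg(Ln)\rceil+1=O(\nu)$. Each link, when created, draws a uniformly random \emph{tag} from $\{1,\dots,\nu^6\}$. Links with tags at most $J$ are tracked from the start.

An event passes through rounds $1,\dots,J$. Round $j$ receives a partition $P_j$ and a set of links $F_j$, and produces $P_{j+1}$ and $F_{j+1}\subseteq F_j$. The partition $P_1$ is our copy of $\Pi_{\ell-1}$, and $F_1$ contains all links. A new link belongs to every $F_j$. Let $D_j$ be the set of links in $F_j$ with tag $j$. Round $j$ uses a contraction to maintain
\[ P_{j+1}=P_j+D_j. \]
It also groups the classes of $P_j$ into \emph{zones}, starting from a single zone, under two invariants:
\begin{description}
\item[(Z1)] No link of $F_{j+1}$ leaves a zone.
\item[(Z2)] A class of $P_j$ that is left by no link of $D_j$ is a zone by itself.
\end{description}

When round $j$ receives the deletion of a link from $F_j$, it first passes the deletion on, if the link is in $F_{j+1}$. For either kind of event, it then updates its contraction and passes on any resulting split.

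At this point, at most two classes can violate (Z2), and we treat them in turn. If a class $C$ in zone $Z$ violates it, we \emph{seal} $C$. That is, we find all links of $F_{j+1}$ that leave $C$, make them tracked, and drop them from $F_{j+1}$. We then replace $Z$ by the zones $C$ and $Z\setminus C$. The dropped links reach round $j+1$ as deletions. All choices of order are made by fixed identifiers of centers and links.

A hidden link belongs to every $F_j$ and to no $D_j$. Hence memberships are recorded only for tracked links, and deleting a hidden link requires no work in the rounds.

\paragraph{Sealed cuts are small.}
Fix the evolution of the representation, and fix which links have each of the tags $1,\dots,j-1$. This determines the whole sequence of states $(P_j,F_j)$ seen by round $j$. A link of $F_j$ with tag $j'<j$ is in $D_{j'}$, so it lies inside a class of $P_{j'+1}$, and hence of $P_j$. This is true after every event that round $j$ receives, because a deletion is passed on before the split it causes. All other links have tag $j$ independently, each with probability at least $\nu^{-6}$.

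Therefore, a class that is left by more than $\nu^8$ links of $F_j$ is left by a link of $D_j$, except with probability $e^{-\nu^2}$. There are polynomially many pairs of a state and a class, and we declare any exception a failure. Barring failure, each sealing drops at most $\nu^8$ links. Each round seals at most $N$ times, so
\begin{equation}\label{eq:T}
E[T]\le\Ot(n)\cdot J/\nu^6+J\nu^8E[N]=\Ot(n/\nu^5).
\end{equation}

\paragraph{Finding the links to drop.}
Give each center its price as its weight, and give each tracked end weight $\nu$. Let $S$ be the lighter of $C$ and $Z\setminus C$. By (Z1), the links of $F_{j+1}$ that leave $S$ are exactly those that leave $C$. We find the tracked ones by testing every tracked end located in $S$. All hidden links are in $F_{j+1}$, so at most $\nu^8$ of them leave $S$, and the store lists them. The expected time is proportional to the weight of $S$. Barring failure, the store's answers are exact, so our requests do not depend on its random choices.

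\paragraph{The tracked links suffice.}
Consider the state after all rounds have finished with an event. Let $a_j$ be the number of classes of $P_j$ that are left by a link of $F_j$. Suppose a link of $F_{j+1}$ leaves a class $A$ of $P_{j+1}$. Then it leaves some class $C\subseteq A$ of $P_j$. By (Z1), $C$ is not a zone. By (Z2), a link of $D_j$ joins $C$ to another class $C'$, which also lies in $A$. Both $C$ and $C'$ count toward $a_j$. Thus $a_{j+1}\le a_j/2$, and $a_{J+1}=0$.

It follows that every link has either been dropped, and is tracked, or lies inside a class of $P_{J+1}=P_1+D_1+\dots+D_J$. So merging the classes of $P_1$ along the tracked links gives the same partition as merging them along all links.

We maintain this partition with one more contraction. After the rounds have finished with an event, we first insert the newly tracked links into this contraction. This merges nothing, since its components already accounted for all links. We then give it the event. Its output changes only by splits, and equals $\Pi_\ell$ at the end of the step.

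\paragraph{Analysis.}
By Lemma \ref{lem:cluster}(d), $E[U]=\Ot(n)$, so updates to the store take $\Ot(n)$ expected time. The $J+1$ contractions take $O((N+T)\nu^4)$ time, which is $\Ot(n/\nu)$ in expectation by \eqref{eq:T}. For sealing, apply Lemma \ref{lem:half} to the zones of each round, treating every price increase as a new item. The expected time over all rounds is
\[ O(\nu^2)\cdot E\Big[\sum_c w(c)+\nu T\Big]=O(\nu^2)\cdot\Ot\big(n/\nu^5+n/\nu^{5/2}+n/\nu^4\big)=O(n). \]
This proves Lemma \ref{lem:layer}. \qed

\section{Handling Sparse Graphs}\label{sec:sparse}

We now prove Lemma \ref{lem:cluster}. We can only afford to maintain distances up to $\Ot(1)$, and many vertices may be farther than that from all centers. However, the neighborhood of such a vertex grows slowly, so it contains a ball with few outgoing edges. We contract these balls, and repeat the construction on the outgoing edges. Set
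\[ s=\nu^{32},\qquad R=1+\lceil t\lg(2s)\rceil . \]

\subsection{The Hierarchy}

Each \emph{level} $i=1,\dots,L$ has a vertex set $V_i$ and an edge set $E_i$. Level 1 is all of $G$, and $V_{i+1}\subseteq V_i$ and $E_{i+1}\subseteq E_i$. Vertices never leave $V_i$, and edges leave $E_i$ only when they are deleted from $G$. The \emph{$i$-nodes} are the components of the graph that $G$ induces on $V_i$, after the edges of $E_i$ are removed. Thus the 1-nodes are single vertices. We maintain two invariants.
\begin{description}
\item[(H1)] Every edge with exactly one endpoint in $V_i$ is in $E_i$. For $i>1$, every edge of $E_i$ has both endpoints in $V_{i-1}$.
\item[(H2)] Vertices join $V_i$ in groups of at most $s$, and each group forms one new $i$-node. An edge can join $E_i$ only at the moment when the first of its endpoints joins $V_i$.
\end{description}
In particular, $i$-nodes can split, but they never merge. Let $H_i$ be the multigraph on the $i$-nodes formed by the edges of $E_i$ with both endpoints in $V_i$.

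An edge $vu$ with $v\in V_i$ and $u\notin V_i$ is an \emph{exit} at $v$. When $v$ joins $V_i$, we may create a level-$i$ center at $v$. For $i<L$, we do so independently with probability $\nu^{-30}$. For $i=L$, we do so exactly when $v$ is incident to an edge of $E_L$. The exits and centers at the vertices of an $i$-node are its \emph{sources}.

The \emph{distance} of an $i$-node, and of each of its vertices at level $i$, is its distance in $H_i$ to a node that has a source. The node is \emph{near} if its distance is at most $R$, and \emph{far} otherwise.

Initially, and after each deletion, we process the levels in increasing order. At level $i$ we update the nodes and their distances. Then, if $i<L$, we repeat the following operation as long as some far $i$-node $x$ lies outside $V_{i+1}$.

\paragraph{Carving.}
Grow a ball around $x$ in $H_i$, ignoring the nodes already in $V_{i+1}$. The \emph{inner} edges of the ball are the edges of $E_i$ with both endpoints in it. Its \emph{boundary} edges are those that lead to other nodes outside $V_{i+1}$. Stop at the first radius where the number of boundary edges is at most $1/t$ times the number of inner edges. Add the vertices of the ball to $V_{i+1}$, and add its boundary edges to $E_{i+1}$.

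\medskip
Carved nodes remain in $H_i$, and distances at level $i$ are still measured through them. As a result, the evolution of $H_i$ depends only on the deletions and on the centers of lower levels. For $i<L$, a given ball of $H_i$ with more than $s$ vertices therefore contains a center, except with probability $e^{-\nu^2}$. There are polynomially many balls over time, and we declare any exception a failure. Thus:
\begin{equation}\label{eq:hit}
\text{for $i<L$, every ball of $H_i$ without a center has at most $s$ vertices.}
\end{equation}

Since $x$ is far, no node within distance $R$ of it has a source. Up to radius $R$, the ball being carved thus has at most $s$ vertices and $3s/2$ inner edges. If the stopping rule fails at radius $r$, the boundary edges become inner at radius $r+1$. The number of inner edges is then positive, and has grown by a factor of at least $1+1/t$. If the rule failed at all radii below $R$, there would be at least $(1+1/t)^{R-1}\ge2s$ inner edges at radius $R$. So carving stops before radius $R$.

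The ball has no exits. Hence every edge of $G$ that leaves it is either a boundary edge, or leads to $V_{i+1}$ and is already in $E_{i+1}$. The ball therefore becomes exactly one $(i+1)$-node, and (H1) and (H2) are preserved.

Let $m_i$ be the number of edges that are ever in $E_i$. An edge is inner in at most one carving at level $i$, so $m_{i+1}\le m_i/t$. Therefore
\begin{equation}\label{eq:mi}
m_i\le 2n/t^{i-1},\qquad E[N]\le Ln/\nu^{30}+2m_L=\Ot(n/\nu^{30}).
\end{equation}

The \emph{level of a vertex} $v$ is the largest $i$ with $v\in V_i$. At the end of a step, the node of $v$ at its own level is near, with one exception. A far $L$-node has no center, so by (H2) it is incident to no edge of $E_L$. Such a node is an entire component of $G$, and it provides the name required in Lemma \ref{lem:cluster}(b).

The \emph{nearest sources} of a node at distance $d$ are the sources of the nodes that are $d$ edges away from it.

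\begin{lemma}\label{lem:mono}
The distance of a vertex at level $i$ never decreases. While it keeps the same finite value, the set of nearest sources of its node only shrinks.
\end{lemma}

\begin{proof}
Let $v$ be in $V_i$ before a step. After the step, take a shortest path, of length $d$, from its node to a source. If the path contains a node that joined $V_i$ in this step, then the edge entering the first such node used to be an exit. So the distance of $v$ was less than $d$. Otherwise, each node of the path is part of an old node. By (H2), the edges of the path and the source at its end existed before, so $v$ had a walk of length $d$ to the same source.
\end{proof}

\subsection{The Forest}

The elements are the centers, and the pairs $(i,v)$ with $v\in V_i$. We set $\tp(v)=(i,v)$, where $i$ is the level of $v$. The \emph{target} of a center is the center itself. The target of a level-$i$ exit $vu$ is $(i-1,u)$, which equals $\tp(u)$ by (H1).

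For each level, we independently choose a random order on its at most $4n$ potential sources. The \emph{anchor} of a near node is the first of its nearest sources in this order. If $v$ lies in a near $i$-node, the parent of $(i,v)$ is the target of the node's anchor. Otherwise, $(i,v)$ is a root.

Each parent is either a center, or an element of a near node one level down. So all elements of near nodes have locations, and all depths are at most $L$. An element is the target of at most three sources, and each of its children lies within distance $R$ of one of them. Nodes have at most $s$ vertices and $3s$ edges, so a tree has $s^{O(RL)}=2^{\Ot(1)}$ elements.

\begin{lemma}\label{lem:anchors}
Fix the evolution of the hierarchy. For any $i$ and $v$, the expected number of successive anchors of the $i$-node containing $v$ is at most
\[ \alpha=(R+1)\big(1+\ln(12s^2)\big)=O(t\lg^2\nu). \]
\end{lemma}

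\begin{proof}
The hierarchy does not depend on the random orders. Consider the period during which $v$ has distance $d\le R$. If $d=0$, its node has at most $4s$ sources. If $d>0$, then $i<L$, and by \eqref{eq:hit} the ball of radius $d-1$ has at most $s$ vertices. So at most $3s$ nodes are $d$ edges away, and there are at most $12s^2$ nearest sources.

By Lemma \ref{lem:mono}, this set only shrinks during the period. List it from the last source to leave to the first. The $j$th source can become the anchor only if it precedes the previous $j-1$ in the random order, which has probability $1/j$. Sum over $j$ and $d$.
\end{proof}

In particular, the expected number of prunes and grafts is $O(nL\alpha)=\Ot(n)$.

\subsection{Links and Layers}

Let $x$ be a near $i$-node at distance $d$. If $d=0$, its \emph{ports} are its sources. If $d>0$, its ports are the edges $vu\in E_i$ with $v\in x$ and $u$ at distance $d-1$, and the target of such a port is $(i,u)$. When a group of vertices joins $V_i$, we number its potential ports, four per vertex, with distinct strings of $\lg(4s)$ bits. These numbers never change.

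Every node has an \emph{identity} and a \emph{generation}. A new node has a fresh identity and generation 0. When a node splits, the part with more vertices keeps both, with ties broken arbitrarily. The other part gets a fresh identity and the next generation. Generations are thus at most $\lg s$.

There are two kinds of links. A link is considered to survive a step if a link with the same \emph{name} exists before and after the step.
\begin{description}
\item[Chain links.] Sort the ports of $x$ by number. For each two consecutive ports, we join their targets by a link. Its layer is $(i,d,g,h)$, where $g$ is the generation of $x$, and $h\ge0$ is the position of the most significant bit in which the two numbers differ. Its name consists of the identity of $x$, the distance $d$, and the longest common prefix of the two numbers. Different consecutive pairs have different prefixes.
\item[Flat links.] If both endpoints of $uv\in E_i$ are in $V_i$ and have the same distance $d\le R$, we join $(i,u)$ and $(i,v)$ by a link. Its layer is $(i,d,\infty,0)$, and its name is $(i,d,uv)$.
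\end{description}

Layers are ordered lexicographically, and there are $O(LR\lg^2s)=\Ot(1)$ of them. For two elements, we write $q\sim_\ell q'$ if their locations are connected by links of layers \emph{strictly below} $\ell$. Short tuples are padded with zeros. For example, $\sim_i$ uses the links of levels below $i$. The relation $\sim_{i,d}$ adds the level-$i$ links with distance below $d$, and $\sim_{i,d,\infty}$ further adds the chain links with distance $d$.

\begin{lemma}\label{lem:static}
The following hold between steps.
\begin{enumerate}
\item[(a)] If $v$ lies in a near $i$-node $x$, then $(i,v)$ has the same location as the target of some port of $x$. Hence the chain links of $x$ connect it to the targets of all ports of $x$.
\item[(b)] If both endpoints of $uv\in E_i$ are in $V_i$ and have distance at most $d\le R$, then $(i,u)\sim_{i,d+1}(i,v)$. Unless both distances equal $d$, we even have $(i,u)\sim_{i,d,\infty}(i,v)$.
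\item[(c)] Let $i\le L+1$. If both endpoints of an edge $uv$ of $G$ have level below $i$, and they are not in a far $L$-node, then $\tp(u)\sim_i\tp(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At distance 0, the anchor is a port. At a positive distance, the nearest sources of $x$ are the union of those of the nodes behind its ports, so $x$ has the same anchor as one of these nodes.

(b) If the two distances are equal, the edge has a flat link. Otherwise, it is a port of the farther node, and (a) applies.

(c) Let $j$ be the larger of the two levels, say that of $v$. If $uv\notin E_j$, then by (H1) both endpoints are in the same $j$-node, and their top elements have the same location. If $uv\in E_j$ and $u\notin V_j$, the edge is an exit with target $\tp(u)$, and (a) applies. In the remaining case, both endpoints have level $j$, and (b) applies.
\end{proof}

Part (c) with $i=L+1$ shows that connected vertices have their locations in one class of $\Pi_\Lambda$. Conversely, parent pointers and links only join elements whose vertices are connected in $G$. This proves Lemma \ref{lem:cluster}(b).

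\subsection{Steps Are Tame}

Fix a step. Nodes, ports, distances and $\loc$ refer to the state after the step, unless we say otherwise. For every element $q$ that has a location, we define a center $\old(q)$. If $q$ existed before the step, $\old(q)$ is its former location, which exists by Lemma \ref{lem:mono}. If $q$ is a new pair $(i,v)$ or a new center at $v$, then $\old(q)$ is the former location of the former $\tp(v)$. This exists because $v$ had level below $L$.

The twin of a new center $c$ is $\old(c)$. We write $\approx_\ell$ for the relation $\sim_\ell$ before the step, with each new center made equivalent to its twin. These are the relations that appear in (T1) and (T2).

We begin with two consequences of Lemma \ref{lem:static}, applied before the step. At level $i$, call a vertex \emph{new} if it joined $V_i$ in this step.
\begin{description}
\item[(F1)] If $v$ and $v'$ are in the same near $i$-node, then $\old(i,v)\approx_i\old(i,v')$.

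Indeed, if the node is part of a former node, the two centers are equal. Otherwise all its vertices are new, and we apply part (c) along a path inside it.

\item[(F2)] Let $uv\in E_i$ have both endpoints in near $i$-nodes. Suppose that each endpoint is new or formerly had distance at most $d$, where $0\le d\le R$. Then $\old(i,u)\approx_{i,d+1}\old(i,v)$. Unless both formerly had distance exactly $d$, we even have $\old(i,u)\approx_{i,d,\infty}\old(i,v)$.

If both endpoints are new, this follows from part (c). If exactly one is new, the edge was an exit, and part (a) gives $\approx_{i,0,\infty}$. If neither is new, it is part (b).
\end{description}

Call a near node \emph{steady} if it is part of a former node that had the same distance.

\begin{lemma}\label{lem:ports}
Let $x$ be a near $i$-node at distance $d$. Let $v\in x$, and let $q$ be the target of a port of $x$.
\begin{enumerate}
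\item[(a)] If $x$ is steady, this port was a port of the former node containing $x$, with the same target. If $x$ is not steady, then $\old(i,v)\approx_{i,d}\old(q)$.
\item[(b)] $\loc(q)\approx_{i,d}\old(q)$.
\item[(c)] $\loc(i,v)\approx_{i,d,\infty}\old(i,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (F1), we may assume that the port is at $v$. Suppose $x$ is steady. If $d=0$, the claim holds because a vertex already in $V_i$ gains no sources. If $d>0$, the port is an edge $vu$. The vertex $u$ is not new, since otherwise $v$ would have had an exit. By Lemma \ref{lem:mono}, the former distance of $u$ was at most $d-1$. Since $v$ had distance $d$, it was exactly $d-1$, and the edge was a port.

Suppose $x$ is not steady. If $d=0$, then $x$ consists of new vertices. If the port is a center, then $\old(q)=\old(i,v)$ by definition. If it is an exit $vu$, both endpoints had level below $i$. The centers $\old(i,v)$ and $\old(q)$ are then the former locations of their top elements, and Lemma \ref{lem:static}(c) applies. If $d>0$, each endpoint of the port is new or formerly had distance at most $d-1$, and (F2) applies.

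We prove (b) and (c) together, by induction on $(i,d)$. If $q$ is a center, then $\loc(q)=q$, and $\old(q)$ is $q$ or its twin. Otherwise, $q$ has level $i-1$ or distance $d-1$, and (b) follows from (c) for that smaller pair.

For (c), use Lemma \ref{lem:static}(a) to choose the port so that $\loc(i,v)=\loc(q)$. By (b), it is enough to show that $\old(q)\approx_{i,d,\infty}\old(i,v)$. If $x$ is not steady, this follows from (a). If $x$ is steady, the chain links of the former node provide the connection.
\end{proof}

We can now prove Lemma \ref{lem:cluster}(a). Consider first the flat link of an edge $uv$, in layer $(i,d,\infty,0)$. If it existed before, Lemma \ref{lem:ports}(c) gives (T1). Otherwise, $u$ and $v$ did not both have distance $d$. Then Lemma \ref{lem:ports}(c) and the second claim of (F2) give (T2).

Now consider a chain link of a node $x$, in layer $(i,d,g,h)$. Let it join the targets $q,q'$ of ports $p<p'$. By Lemma \ref{lem:ports}(b), we may replace the locations of its ends by $\old(q)$ and $\old(q')$. There are three cases.
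\begin{itemize}
\item \emph{The node is not steady.} Then the link is new. By Lemma \ref{lem:ports}(a), $\old(q)\approx_{i,d}\old(q')$, which gives (T2).

\item \emph{The node is steady and has a fresh identity.} Again the link is new. Both $p$ and $p'$ were ports of the former node, whose generation was $g-1$. Its chain links connect $\old(q)$ to $\old(q')$ in layers below $(i,d,g,0)$, which gives (T2).

\item \emph{The node is steady and has kept its identity.} Let the numbers of $p$ and $p'$ begin with $\sigma0$ and $\sigma1$. Both were ports before, so the former node had a link with the same name. That link joined the targets of its last port beginning with $\sigma0$ and its first port beginning with $\sigma1$. The former ports beginning with $\sigma0$ were consecutive and included $p$. The chain links among them had layers $(i,d,g,h')$ with $h'<h$. The same is true for $\sigma1$ and $p'$. This gives (T1).
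\end{itemize}

\subsection{Traffic and Running Time}

A center carries at most two ends. A pair $(i,v)$ carries ends only on behalf of the edges of $E_i\supseteq E_{i+1}$ at $v$. Each of these three edges accounts for at most two ends of level $i$ and two of level $i+1$. So a pair carries at most 12 ends at a time, which completes Lemma \ref{lem:cluster}(c). Moreover, at most $2m_i$ pairs of level $i$ ever carry an end.

Define $Y(c)=0$ for centers. Let $Y(i,v)$ be the sum of $2+Y(q)$, where $q$ runs over the targets of the successive anchors of the $i$-node containing $v$. Each anchor causes at most one graft and one prune of $(i,v)$. Thus $Y(i,v)$ bounds the number of prunes and grafts that ever displace $(i,v)$.

Fix the evolution of the hierarchy. The anchors at level $i$ depend only on the random order of that level, while the values $Y(q)$ of their targets depend only on lower levels. Lemma \ref{lem:anchors} and induction therefore give
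\[ E[Y(i,v)]\le2(\alpha+\alpha^2+\dots+\alpha^i)\le4\alpha^i. \]
By \eqref{eq:mi}, the expected traffic is at most
\[ \sum_{i=1}^L 12\cdot2m_i\cdot4\alpha^i=O\big(ntL\,(\alpha/t)^L\big). \]
This is where we need the lower bound on $t$. We have $\alpha/t\le\lg^3\nu\le t^{1/60}$ and $t^L\le t^2\nu^{30}$. Hence $(\alpha/t)^L=\Ot(\sqrt\nu)$, and the expected traffic is $\Ot(n\sqrt\nu)$.

It remains to maintain the representation in $\Ot(n)$ expected time, which also bounds the number of changes. We consider one level at a time.

\paragraph{Nodes.}
A carving takes time linear in the number of vertices carved. Each group that joins $V_i$ gets its own HDT structure on at most $s$ vertices, which detects its splits in $\Ot(1)$ amortized time. We find the smaller part of a split by lockstep search, and move its vertices to a new node. A vertex is moved at most $\lg s$ times.

\paragraph{Distances.}
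We follow Even and Shiloach \cite{ES81}. Each node has a label in $\{0,\dots,R+1\}$ that is at most its distance. New nodes start at 0, and the parts of a split inherit the label, which is valid by Lemma \ref{lem:mono}. A node is \emph{supported} if it has a source or an edge to a node with a smaller label, and we keep a count of these supports. While some node with label at most $R$ is unsupported, we raise its label by one.

A node whose label equals its distance is supported, so labels remain lower bounds. When the process stops, a node with label $d\le R$ has a path of at most $d$ edges to a source. So near nodes have exact labels, and far nodes have label $R+1$. Raising a label takes time linear in the size of the node, for a total of $O(nR)$.

\paragraph{Anchors.}
Each near node keeps its ports in a heap. The key of a port is the rank of the port itself if it is a source, and otherwise the rank of the anchor behind it. Once distances are settled, we update the affected nodes in order of increasing distance. The anchor of a node is thus changed at most once per step, directly to its correct value. A change costs $\Ot(1)$ per vertex of the node. By Lemma \ref{lem:anchors}, the expected total is $\Ot(n)$.

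\paragraph{Links.}
We rebuild the heap, the sorted port list and the chain links of a node whenever its identity or distance changes. This involves each vertex $O(R+\lg s)$ times. At other times, ports only disappear, by Lemma \ref{lem:ports}(a), and each disappearance changes $O(1)$ links. An edge has at most $R+1$ flat links per level over time. We report the net changes at the end of each step.

\medskip
This completes the proof of Lemma \ref{lem:cluster}. \qed

\section{Handling High Traffic}\label{sec:store}

We finally prove Lemma \ref{lem:store}. The natural solution keeps a linear sketch of the hidden ends at each center. However, it pays for every end that changes location, so its running time is at least the traffic. We instead give links keys of $O(\lg\lg n)$ bits, which can be moved many at a time. Such keys do not identify links, so we also keep enough history to trace a key back to its owner.

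\subsection{Setup for the Store}

Each link draws a uniformly random \emph{key} of $37\lg\nu$ bits. It also draws an independent random \emph{fingerprint} of $\Theta(\lg n)$ bits, with a sufficiently large constant. Both ends carry these values. Let $k=\sqrt\nu$. Note that $k$ fields of $O(\lg\nu)$ bits occupy $o(\lg n)$ bits. Hence we can sort, merge or renumber a constant number of such packed words in constant time, using tables of size $n^{o(1)}$.

We store each tree of the forest as an Euler tour. Each element has an opening and a closing token, and its ends are placed just after its opening token. The tour is kept in the leaves of an AVL tree with parent pointers. By Lemma \ref{lem:cluster}(c), this tree has depth $\Ot(1)$. A prune or graft takes $O(1)$ splits and concatenations. Every node of the AVL tree stores:
\begin{itemize}
\item the numbers of hidden ends and of tracked ends below it;
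\item the exclusive-or of the fingerprints of the hidden ends below it;
\item if there are at most $k$ such hidden ends, their keys, packed in order into one word;
\item a \emph{snapshot}, which is an immutable record holding its number of hidden ends and pointers to the snapshots of its children. The snapshot of a leaf points to its end, if it has one.
\end{itemize}
All of these are computed from the children in constant time. Recomputing a node creates a new snapshot and leaves the previous one intact. Given any snapshot, however old, we can find the $j$th hidden end that was below it in $\Ot(1)$ time. The AVL trees directly support finding locations, and counting and listing tracked ends.

A \emph{block} is the packed word and the snapshot of a node with at most $k$ hidden ends. Consider a tour with $z$ hidden ends. At each depth of its AVL tree, at most $z/k$ nodes have more than $k$ hidden ends. So we can partition the hidden ends into $\Ot(1+z/k)$ blocks, in the same amount of time.

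Each center has a \emph{log}, which is a list of blocks. Whenever hidden ends arrive at a center or depart from it through a graft or prune, we append their blocks to its log. A single hidden end that is attached, detached or made tracked is logged as a block of its own, provided that it has a location. We call each occurrence of an end in a log an \emph{entry}. We do not distinguish arrivals from departures. The invariant is that
\begin{equation}\label{eq:log}
\text{an end has an odd number of entries at $c$ if and only if it is hidden and located at $c$.}
\end{equation}
In total, the logs receive $\Ot(U)$ blocks.

We view a block as $k$ slots, some of which may be empty. Whenever a log has accumulated $X=\nu^{25}$ new slots, we turn them into a \emph{run}. That is, we label each key with its slot number, and sort by key, with empty slots last. Merge sort on packed words does this in $O((X/k)\lg X)$ time, which is $\Ot(1)$ per block. The slot number of an entry identifies its block and its position there, so we can retrieve its end in $\Ot(1)$ time.

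The total update time is thus $\Ot(U)$. We define the price of a center with $\rho$ runs to be $\nu^{25}+\rho\nu^{22}$. There are $\Ot(Uk/X)$ runs in all, so the prices sum to $N\nu^{25}+\Ot(U/\nu^{5/2})$.

\subsection{Proof of Lemma \ref{lem:store}}

Only the listing operation remains. We are given a set $S$ of centers, which we mark. Call the hidden links that leave $S$ \emph{wanted}. There are at most $\nu^8$ of them, and we can test in $\Ot(1)$ time whether a given link is wanted. We first sort the unfinished part of each log in $S$ into a temporary run, in $O(X)$ time per center. Let $\rho$ be the total number of runs in $S$, including the temporary ones.

\paragraph{Recovery algorithm.}
For a bit string $\sigma$, let $\pi(\sigma)$ be the parity of the number of entries in these runs whose key begins with $\sigma$. We can compute it in $\Ot(\rho)$ time by binary searches. By \eqref{eq:log}, it equals the parity of the number of wanted links whose key begins with $\sigma$.

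We evaluate $\pi$ on all $\nu^{20}$ strings of length $20\lg\nu$. At most $\nu^8$ of them have odd parity. We extend each of these one bit at a time, keeping the parity odd, until it is a full key. For each key obtained, and each run that contains it, we retrieve the first entry with this key and test whether its link is wanted. All of this takes $\Ot(\rho\nu^{20})$ time.

We then check the result. The exclusive-or of the fingerprint fields at the roots of the tours of $S$ equals the exclusive-or of the fingerprints of all wanted links. We compare it with the exclusive-or over the distinct wanted links that we found. If the two agree, we return those links. Otherwise, we test every entry of every run, in $\Ot(\rho X)$ time. By \eqref{eq:log}, this finds all wanted links.

\paragraph{Analysis.}
The set of wanted links missed by the first search does not depend on the fingerprints. If it is nonempty, the check passes with probability $n^{-\Omega(1)}$, with as large a constant as we like. We declare this a failure.

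The contents of the logs, as lists of ends, do not depend on the keys. For each wanted link, fix one run in which it has an entry. The first search finds all wanted links, unless one of two things happens:
\begin{itemize}
\item two wanted links agree on the first $20\lg\nu$ bits of their keys;
\item a wanted link shares its key with a different link that has an entry in its fixed run.
\end{itemize}
These have total probability at most
\[ \frac{(\nu^8)^2}{\nu^{20}}+\frac{\nu^8X}{\nu^{37}}=\frac{2}{\nu^4}. \]
The expected time is therefore
\[ O(|S|X)+\Ot(\rho\nu^{20})+\Ot(\rho X/\nu^4)=O\big(|S|\nu^{25}+\rho\nu^{22}\big)=O\Big(\sum_{c\in S}w(c)\Big). \]
This proves Lemma \ref{lem:store}, and with it Theorems \ref{thm:main} and \ref{thm:trade}. \qed

\section{Open Problems}\label{sec:open}

The main remaining question is whether decremental connectivity can be solved in linear total time on all graphs. The rounds of Section \ref{sec:rounds} already take $O(n)$ time. All the factors of $\lg\lg n$ come from local work, namely maintaining the hierarchy and the store. Applying our construction recursively looks natural, but it multiplies the number of levels, and our bound on the traffic is exponential in that number. In the other direction, we know of no superconstant amortized lower bound.

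Our data structure is Monte Carlo, because it trusts that a cut with no sampled link is small, and that matching fingerprints mean equal sets. We do not know whether a Las Vegas or deterministic structure can achieve $o(\lg n)$ amortized time on sparse graphs.

Finally, the bound of \cite{AKL23} extends to 2-edge-connectivity. Our representation certifies each vertex by a single path to a center, so it does not preserve bridges. It would be interesting to find a tame representation that does.

\begin{thebibliography}{HHKPT23}\small

\bibitem[AKL+23]{AKL23} A.~Aamand, A.~Karczmarz, J.~{\L}\k{a}cki, N.~Parotsidis, P.~M.~R.~Rasmussen, and M.~Thorup. Optimal decremental connectivity in non-sparse graphs. In \emph{Proc.\ ICALP}, 2023. arXiv:2111.09376.

\bibitem[AGM12]{AGM12} K.~J.~Ahn, S.~Guha, and A.~McGregor. Analyzing graph structure via linear measurements. In \emph{Proc.\ SODA}, 2012.

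\bibitem[AH97]{AH97} S.~Albers and T.~Hagerup. Improved parallel integer sorting without concurrent writing. \emph{Inform.\ and Comput.}, 136, 1997.

\bibitem[AKPW95]{AKPW95} N.~Alon, R.~M.~Karp, D.~Peleg, and D.~West. A graph-theoretic game and its application to the $k$-server problem. \emph{SIAM J.\ Comput.}, 24, 1995.

\bibitem[AHR98]{AHR98} S.~Alstrup, T.~Husfeldt, and T.~Rauhe. Marked ancestor problems. In \emph{Proc.\ FOCS}, 1998.

\bibitem[ASS97]{ASS97} S.~Alstrup, J.~P.~Secher, and M.~Spork. Optimal on-line decremental connectivity in trees. \emph{Inform.\ Process.\ Lett.}, 64, 1997.

\bibitem[BKS12]{BKS12} S.~Baswana, S.~Khurana, and S.~Sarkar. Fully dynamic randomized algorithms for graph spanners. \emph{ACM Trans.\ Algorithms}, 8, 2012.

\bibitem[CP10]{CP10} T.~M.~Chan and M.~P\v{a}tra\c{s}cu. Counting inversions, offline orthogonal range counting, and related problems. In \emph{Proc.\ SODA}, 2010.

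\bibitem[CZ20]{CZ20} S.~Chechik and T.~Zhang. Dynamic low-stretch spanning trees in subpolynomial time. In \emph{Proc.\ SODA}, 2020.

\bibitem[ES81]{ES81} S.~Even and Y.~Shiloach. An on-line edge-deletion problem. \emph{J.\ ACM}, 28, 1981.

\bibitem[FG19]{FG19} S.~Forster and G.~Goranci. Dynamic low-stretch trees via dynamic low-diameter decompositions. In \emph{Proc.\ STOC}, 2019. arXiv:1804.04928.

\bibitem[FS89]{FS89} M.~L.~Fredman and M.~E.~Saks. The cell probe complexity of dynamic data structures. In \emph{Proc.\ STOC}, 1989.

\bibitem[HK99]{HK99} M.~R.~Henzinger and V.~King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. \emph{J.\ ACM}, 46, 1999.

\bibitem[HLT01]{HLT01} J.~Holm, K.~de~Lichtenberg, and M.~Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. \emph{J.\ ACM}, 48, 2001.

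\bibitem[HR21]{HR21} J.~Holm and E.~Rotenberg. Good $r$-divisions imply optimal amortized decremental biconnectivity. In \emph{Proc.\ STACS}, 2021. arXiv:1808.02568.

\bibitem[HHKPT23]{HHKPT23} S.-E.~Huang, D.~Huang, T.~Kopelowitz, S.~Pettie, and M.~Thorup. Fully dynamic connectivity in $O(\log n(\log\log n)^2)$ amortized expected time. \emph{TheoretiCS}, 2, 2023. arXiv:1609.05867.

\bibitem[KKM13]{KKM13} B.~M.~Kapron, V.~King, and B.~Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. In \emph{Proc.\ SODA}, 2013.

\bibitem[{\L}S17]{LS17} J.~{\L}\k{a}cki and P.~Sankowski. Optimal decremental connectivity in planar graphs. \emph{Theory Comput.\ Syst.}, 61, 2017. arXiv:1409.7240.

\bibitem[Meh88]{Meh88} K.~Mehlhorn. A faster approximation algorithm for the Steiner problem in graphs. \emph{Inform.\ Process.\ Lett.}, 27, 1988.

\bibitem[PD06]{PD06} M.~P\v{a}tra\c{s}cu and E.~D.~Demaine. Logarithmic lower bounds in the cell-probe model. \emph{SIAM J.\ Comput.}, 35, 2006. arXiv:cs/0502041.

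\bibitem[PT11]{PT11} M.~P\v{a}tra\c{s}cu and M.~Thorup. Don't rush into a union: take time to find your roots. In \emph{Proc.\ STOC}, 2011. arXiv:1102.1783.

\bibitem[RZ12]{RZ12} L.~Roditty and U.~Zwick. Dynamic approximate all-pairs shortest paths in undirected graphs. \emph{SIAM J.\ Comput.}, 41, 2012.

\bibitem[ST86]{ST86} N.~Sarnak and R.~E.~Tarjan. Planar point location using persistent search trees. \emph{Comm.\ ACM}, 29, 1986.

\bibitem[Tar75]{Tar75} R.~E.~Tarjan. Efficiency of a good but not linear set union algorithm. \emph{J.\ ACM}, 22, 1975.

\bibitem[Tho99]{Tho99} M.~Thorup. Decremental dynamic connectivity. \emph{J.\ Algorithms}, 33, 1999.

\end{thebibliography}

\end{document}
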